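\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\ov}{\operatorname{ov}}
\newcommand{\gain}{\operatorname{gain}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\title{Robust Community Detection on Every Bounded-Degree Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study two-community detection when the network is not random. Hidden labels sit on the vertices of an arbitrary bounded-degree graph, each edge carries a noisy measurement of whether its endpoints agree, and an adversary may rewrite a small constant fraction of the measurements. We show that this problem has no statistical--computational gap beyond a factor of four. Whenever some estimator, of any running time, achieves robust weak recovery from one measurement per edge, a polynomial-time algorithm achieves it from four. The factor does not depend on the graph, its degree or the noise channel. On expanders the conclusion holds even if the competing estimator faces no adversary. Earlier robust algorithms near the recovery threshold rely on the graph being random and locally tree-like.

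The algorithm regresses each label on the labels around it, using only the local posterior, and combines these regressions with a semidefinite program. The main step shows that the regressions succeed whenever a related bond percolation has a giant cluster. It replaces the spectral theory of the nonbacktracking matrix by the subadditive ergodic theorem, applied along a random walk on that cluster.
\end{abstract}

\section{Introduction}

The sparse \emph{stochastic block model} with two communities is by now very well understood. Its labels can be estimated better than by chance exactly above the Kesten--Stigum threshold \cite{DKMZ11,MNS15,Mas14,MNS18,BLM15}. This can be done efficiently even when an adversary edits a small constant fraction of the edges \cite{DdNS21,MRW24}. Recently Hopkins, Hua, Mohanty, Rajaraman and Steurer \cite{HHMRS26} showed that the optimal accuracy survives such edits as well.

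One reason to ask for robustness is that real networks are not drawn from the model. But a graph within $\eta n$ edits of a sparse random graph still looks like a tree around most of its vertices, and the analyses above depend on this. A network in which every vertex lies in a triangle, or which is glued together from pieces of a lattice, is out of their reach. So it is natural to ask whether the tractability of two-community detection comes from the random graph or from the problem itself.

\paragraph{Community detection on a host graph.}
Let $G$ be a known graph on $n$ vertices, and let $\sigma\in\{\pm1\}^n$ be uniform. A \emph{channel} $Q$ is a pair $Q_+,Q_-$ of distributions on a finite set. A \emph{measurement} of an edge $xy$ is a sample from $Q_{\sigma_x\sigma_y}$. Measurements are independent given $\sigma$. We quantify the noise by the Bhattacharyya coefficient
\[
z=z(Q)=\sum_o\sqrt{Q_+(o)Q_-(o)},
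\]
and assume $0<z<1$, which excludes only noiseless and useless channels. There are two standard examples. In the \emph{block model on $G$}, each edge is retained with one probability if its endpoints agree and another if they do not. In \emph{$\mathbb Z_2$ synchronization}, we see $\sigma_x\sigma_y$ flipped with probability $(1-\lambda)/2$, and $z=\sqrt{1-\lambda^2}$.

Write $Y$ for the measurements. The \emph{robust overlap} of a randomized estimator $\hat\sigma$ with values in $\{\pm1\}^n$ is
\[
\ov_\eta(\hat\sigma)=\E_{\sigma,Y}\ \min_{Y'}\ \frac1n\,\E_{\rm coins}\,|\ip{\hat\sigma(G,Y'),\sigma}|,
\]
where $Y'$ ranges over all inputs that differ from $Y$ on at most $\eta n$ edges. \emph{Weak recovery} means that the overlap is bounded away from zero.

\begin{theorem}[Main theorem]\label{thm:main}
For every $\Delta$, $Q$ and $\delta>0$ there are $\eta,c>0$, $n_0$ and a polynomial-time algorithm with the following property. Let $G$ be any graph with $n\ge n_0$ vertices and maximum degree at most $\Delta$. If some estimator using one measurement per edge has $\ov_\delta\ge\delta$, then the algorithm, using four measurements per edge, has $\ov_\eta\ge c$.
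\end{theorem}

The theorem reduces to the case of expanders, where we prove an explicit criterion. Let $\tau_p(x,y)$ be the probability that $x$ and $y$ are connected in bond percolation on $G$ with parameter $p$, and put $\chi_p(G)=n^{-2}\sum_{x,y}\tau_p(x,y)$. This quantity is bounded away from zero exactly when a giant cluster appears with probability bounded away from zero.

\begin{theorem}[Percolation implies efficient robust recovery]\label{thm:exp}
For every $\Delta$, $Q$, $\gamma,\delta>0$ and $0<p<\frac{1-z}{1+z}$ there are $\eta,c>0$, $n_0$ and a polynomial-time algorithm with the following property. On every graph with $n\ge n_0$ vertices, maximum degree at most $\Delta$, spectral gap at least $\gamma$ and $\chi_p(G)\ge\delta$, the algorithm has $\ov_\eta\ge c$ from one measurement per edge.
\end{theorem}

In the other direction, the information-percolation bound \cite{PW20,AB20} says that every estimator on every graph has
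\begin{equation}\label{eq:converse}
\ov_0(\hat\sigma)\le\chi_{1-z^2}(G)^{1/4}.
\end{equation}
Taking four measurements replaces $z$ by $z^4$, and
\begin{equation}\label{eq:four}
\frac{1-z^4}{1+z^4}=(1-z^2)\,\frac{1+z^2}{1+z^4}>1-z^2 .
\end{equation}
So on expanders, four measurements let a robust and efficient algorithm succeed wherever the Bayes estimator succeeds with one measurement and no adversary.

The point of Theorem~\ref{thm:exp} is that the condition on $p$ involves neither $\gamma$ nor $\Delta$. The gap may be tiny, and the graph may look like anything up to a very large scale. For example, one may replace each vertex of an expander by a large grid and each edge by a long strip. A direct use of the Grothendieck argument of \cite{GV16} would need a number of measurements that grows as the gap shrinks.

\paragraph{What we do not prove.}
We obtain weak recovery and not the optimal accuracy, and we do not know whether four can be lowered to one. The host graph has bounded degree, so our results do not contain those of \cite{HHMRS26}, whose host is complete. The constants $\eta$, $c$ and $n_0$ come from a compactness argument and are not explicit. On a graph such as a grid the adversary makes weak recovery impossible, and Theorem~\ref{thm:main} says nothing about recovery there without an adversary.

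\paragraph{Our algorithm: local regression and a semidefinite program.}
The algorithm for expanders is given below. Write $\clip_T$ for coordinatewise truncation to $[-T,T]$, and $P$ for the lazy random walk matrix of $G$. All parameters are constants.

\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Algorithm 1} (parameters $\Lambda,T,K,R$ and $\ell,T'$).
\begin{enumerate}
\item \emph{Split.} Turn the measurement of each edge $e$ into a slightly noisier measurement $Y^0_e$ and two weak noisy signs $Y^1_e,Y^2_e$ of bias $\lambda_0$ (Lemma~\ref{lem:split}).
\item \emph{Regress.} For each vertex $x$, use $Y^0,Y^1$ in the radius-$R$ ball around $x$ to choose a vector $a_x$ of small norm such that $\ip{a_x,\sigma}$ predicts $\sigma_x$ (Definition~\ref{def:gain}). Let $M$ be the matrix with rows $a_x$.
\item \emph{Compare.} Fix a shortest path between each two vertices $x,y$ at distance at most $\ell$. Set $F_{xy}=P^\ell(x,y)\prod_e (Y^2_e/\lambda_0)$, where $e$ runs over that path. Set the other entries of $F$ to $0$.
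\item \emph{Aggregate.} Maximize $\sum_{x,y}F_{xy}\ip{v_x,v_y}$ over vectors $v_x,b_x$ subject to
\[
\|b_x\|=1,\quad \|v_x\|\le T,\quad \sum_x\|v_x\|^2\le4n,\quad \sum_x\Big\|v_x-\sum_yM_{xy}b_y\Big\|^2\le \frac n\Lambda .
\]
\item \emph{Round.} Draw a standard Gaussian vector $g$. Output independent signs $\hat\sigma_x$ with means $\clip_{T'}(\ip{v_x,g})/T'$.
\end{enumerate}
\end{minipage}}
\end{center}

Step 2 is a table lookup, since there are finitely many possible balls with data. Step 4 is a semidefinite program. We ignore numerical precision, as the analysis has constant slack.

\subsection{Related work}

\paragraph{Robust recovery on random graphs.}
The algorithms of \cite{DdNS21,MRW24,HHMRS26} reach the exact threshold, but on random graphs. We share the outline of \cite{HHMRS26}: build a matrix from local statistics, and extract a delocalized vector from it by semidefinite programming. Their matrix is a corrected Bethe Hessian, whose analysis rests on the spectrum of the nonbacktracking matrix \cite{BLM15}. No such spectral information is available on a general graph.

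\paragraph{Recovery on general graphs.}
Exact recovery on general host graphs is studied in \cite{ABBS14,CSG16}; it needs the total signal at each vertex to grow with $n$. Approximate recovery at small noise, with noisy vertex labels as side information, is studied for planar graphs and expanders in \cite{GRSY14} and for graphs with suitable tree decompositions in \cite{FRS18}. Weak recovery on grids at small noise is due to \cite{AMMSS18}. We are not aware of an earlier efficient algorithm, robust or not, that comes within a universal factor of the weak recovery threshold on all bounded-degree expanders.

\paragraph{Ideas we borrow.}
The bound \eqref{eq:converse} is due to Polyanskiy and Wu \cite{PW20} and Abbe and Boix-Adser\`a \cite{AB20}, and extends the bound for trees of \cite{EKPS00}. The value $1-z^2$ for general channels appears in \cite{OP22}. Averaging along random paths that rarely intersect goes back to \cite{Lyo90,BPP98}, and was used for synchronization in \cite{AMMSS18,GS22}. Our sprinkling argument follows Alon, Benjamini and Stacey \cite{ABS04}, and our expander decomposition follows \cite{KVV04}.

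\section{Technical overview}

\paragraph{The adversary reduces the problem to expanders.}
By deleting $\delta n$ edges one can break any bounded-degree graph into small parts and expanders. The adversary can erase the measurements on those edges. So if robust recovery is possible, it is possible inside an expander of linear size, and by \eqref{eq:converse} that expander percolates.

\paragraph{Predicting a label from many other labels.}
Suppose that the data near $x$ give us a vector $a_x$ such that $\ip{a_x,\sigma}$ is correlated with $\sigma_x$, although $\|a_x\|^2\le1/K$ for a huge $K$. On a tree above the Kesten--Stigum threshold, a signed average over a distant sphere has this property. We cannot evaluate $\ip{a_x,\sigma}$, since it involves unknown labels. But $M\sigma$ is correlated with $\sigma$, and $\|M\|_F^2\le n/K$. Hence a constant part of $\sigma$ lies in a known subspace of dimension $O(n/K)$. On so small a subspace, even very weak fresh measurements are almost noiseless, and the spectral gap lets a semidefinite program locate $\sigma$.

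For this to work, the correlation must stay bounded away from zero as $K\to\infty$. It may be arbitrarily small, and the gap only affects how large $K$ has to be. This is why the gap does not enter the threshold.

\paragraph{The main challenge: short cycles.}
The usual way to build $a_x$ is to multiply measurements along random paths and average. This fails when the paths intersect too often, as they do in a planar patch, even though recovery is possible there by nonlinear means. The Bayes estimator of $\sigma_x\sigma_y$ handles such patches. Its quality is at least a percolation probability (Lemma~\ref{lem:info}). But we have no control on the correlations between the Bayes estimators for different $y$.

\paragraph{Key idea: the cost of a path equals its spread.}
We use both methods, at different scales. Let $X_t$ be a random walk on the giant cluster of an auxiliary percolation. Let $D_t$ be minus the logarithm of the probability that $X_0$ and $X_t$ are joined by an open path of length at most $t$. By the subadditive ergodic theorem, $D_t\approx at$ for some rate $a$. This one rate has two meanings.
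\begin{itemize}
\item It measures \emph{spread}. The walk reaches $y$ only if an open path leads there, so each typical endpoint has probability at most about $e^{-at}$.
\item It measures \emph{cost}. In a tube of large constant width around the trajectory, the endpoints are connected with probability about $e^{-at}$. So the Bayes estimator in the tube, rescaled to be unbiased, has second moment at most about $e^{at}$.
\end{itemize}
We run the walk at a slightly smaller percolation parameter than the data allow. This makes the cost strictly smaller than the spread, which is exactly what is needed for an average over trajectories to have bounded variance. If $a=0$ the tubes are almost free, and the spread comes from the expansion of the cluster.

\section{Preliminaries}

All graphs have maximum degree at most $\Delta$. A ball of radius $r$ has at most $V_r=(\Delta+1)^r$ vertices. The lemmas of this section are proved in Appendix~\ref{app}.

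\subsection{Expansion}

For a graph $H$ with Laplacian $L_H$, the \emph{lazy walk} is $P_H=I-L_H/(2\Delta)$. It is symmetric and stochastic, with eigenvalues in $[0,1]$. The \emph{spectral gap} of $H$ is one minus the second largest of them.

\begin{fact}[Cheeger's inequality \cite{Moh89}]\label{fact:cheeger}
If $H$ has gap at least $\gamma$, then every set $S$ of at most half of its vertices has at least $\Delta\gamma|S|$ outgoing edges. If the gap is below $\gamma$, one can find in polynomial time a nonempty such set with at most $2\Delta\sqrt\gamma\,|S|$ outgoing edges.
\end{fact}

\begin{lemma}[Decomposition]\label{lem:decomp}
For all $\alpha,\beta\in(0,1)$ there is $\gamma>0$ such that every graph on $n>1/\alpha$ vertices can be partitioned in polynomial time as follows. At most $\beta n$ edges join different parts, and every part with more than $\alpha n$ vertices induces a graph with gap at least $\gamma$.
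\end{lemma}

\subsection{Percolation and subadditivity}

Let $\tau_p^t(x,y)$ be the probability that $x$ and $y$ are joined by an open path of length at most $t$.

\begin{fact}[{\cite[Theorems 2.4 and 2.38]{Gri99}}]\label{fact:perc}
Increasing events $A,B$ on finitely many edges satisfy $\Pr_p(A\cap B)\ge\Pr_p(A)\Pr_p(B)$ (Harris's inequality). Also $\Pr_{p^\kappa}(A)\ge\Pr_p(A)^\kappa$ for $0<\kappa\le1$.
\end{fact}

\begin{fact}[Kingman \cite{Kin68}]\label{fact:kingman}
Let $(D_{s,t})_{0\le s\le t}$ be random variables whose joint law is invariant under $(s,t)\mapsto(s+1,t+1)$. Suppose $D_{r,t}\le D_{r,s}+D_{s,t}$ and $0\le D_{s,t}\le C(t-s)$. Then $D_{0,t}/t$ converges almost surely and in $L^1$ to a random variable.
\end{fact}

\subsection{Measurements}

\begin{lemma}[Information and percolation]\label{lem:info}
On any graph, with one measurement per edge, $r_{xy}=\E[\sigma_x\sigma_y\mid Y]$ satisfies
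\[
\tau_{(1-z)/(1+z)}(x,y)\le\E\, r_{xy}^2\le\tau_{1-z^2}(x,y).
\]
\end{lemma}

The upper bound is the information-percolation bound. It implies \eqref{eq:converse}, because
\[
\ov_0(\hat\sigma)^2\le n^{-2}\sum_{x,y}\E[\hat\sigma_x\hat\sigma_y r_{xy}]\le\Big(n^{-2}\sum_{x,y}\E\,r_{xy}^2\Big)^{1/2}.
\]
The lower bound has a short proof with two replicas, in the spirit of Ginibre's duplicate variables \cite{Gin70}. It concerns the Bayes estimator, so we can afford to use it only on subgraphs of constant size.

\begin{lemma}[Splitting]\label{lem:split}
For every $z'>z(Q)$ there are a channel $Q^0$ of full support with $z(Q^0)<z'$, a number $\lambda_0\in(0,1)$, and a randomized map with the following property. For both signs $s$, the map turns a sample from $Q_s$ into independent $Y^0\sim Q^0_s$ and $Y^1,Y^2\in\{\pm1\}$ with $\E Y^1=\E Y^2=\lambda_0s$.
\end{lemma}

\section{From local predictors to robust recovery}\label{sec:assemble}

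In this section we state our two main technical results and deduce Theorems~\ref{thm:exp} and~\ref{thm:main} from them.

Fix $\Delta,Q,\gamma,\delta,p$ as in Theorem~\ref{thm:exp}. Constants may depend on these without mention. Call a graph \emph{admissible} if it has gap at least $\gamma$ and $\chi_p\ge\delta$. Apply Lemma~\ref{lem:split} to every edge independently, with $z'$ so close to $z$ that
\[
p_1:=\frac{1-z(Q^0)}{1+z(Q^0)}>p .
\]
For $e=xy$ and $i=1,2$, the noise variables $Y^i_e\sigma_x\sigma_y$ are i.i.d.\ with mean $\lambda_0$, and are independent of $(\sigma,Y^0)$.

\begin{definition}[Local regression]\label{def:gain}
Let $\Lambda,T,K\ge1$. For a vertex $x$ and $a\in\R^n$, put $u=\ip{a,\sigma}$ and
\[
\phi_x(a)=2\sigma_xu-u^2-\Lambda\,(|u|-T)_+^2-K\|a\|^2 .
\]
Among vectors supported on the radius-$R$ ball around $x$, let $a_x$ maximize the conditional expectation of $\phi_x(a)$ given $Y^0,Y^1$ on the edges inside that ball. Define
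\[
\gain(G;\Lambda,T,K,R)=\frac1n\sum_x\E\,\phi_x(a_x).
\]
\end{definition}

This is ridge regression with an extra penalty on large predictions. The gain is nondecreasing in $T$ and in $R$. Since $\phi_x(a)\le1-K\|a\|^2$ and $\phi_x(0)=0$, for every possible input we have
\begin{equation}\label{eq:row}
\|a_x\|^2\le1/K .
\end{equation}

The first result says that the gain stays positive however large the penalties are. We prove it in Section~\ref{sec:local}.

\begin{theorem}[Percolation gives local predictors]\label{thm:local}
Every sequence of admissible graphs with $n\to\infty$ has a subsequence and a constant $c>0$ with the following property. For every $\Lambda$ there is $T$ such that for every $K$ there is $R$ for which $\gain(G;\Lambda,T,K,R)\ge c$ for all large graphs $G$ of the subsequence.
\end{theorem}

The second says that positive gain is enough, with the quantifiers in the matching order. We prove it in Section~\ref{sec:sdp}.

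\begin{theorem}[Local predictors give robust recovery]\label{thm:sdp}
For every $c\in(0,1]$ there is $\Lambda=\Lambda(c)$ such that for every $T$ there is $K=K(c,T)$ for which the following holds for every $R$. There are $\eta,c'>0$ and $n_0,\ell,T'$ such that Algorithm~1 has $\ov_\eta\ge c'$ on every graph with $n\ge n_0$ vertices, gap at least $\gamma$ and $\gain(G;\Lambda,T,K,R)\ge c$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
We claim that there is an integer $q$ such that every admissible graph with $n\ge q$ satisfies
\begin{equation}\label{eq:finite}
\gain\big(G;\Lambda(1/i),T,K(1/i,T),q\big)\ge1/i\quad\text{for some }i,T\in\{1,\dots,q\}.
\end{equation}
Otherwise take a counterexample $G_q$ for each $q$, and apply Theorem~\ref{thm:local} to this sequence. Choose $i$ with $1/i\le c$. Take the $T$ given for $\Lambda(1/i)$, rounded up to an integer, and then the $R$ given for $K(1/i,T)$. For large $q$ in the subsequence we have $q\ge\max\{i,T,R\}$, so $G_q$ satisfies \eqref{eq:finite}. This is a contradiction.

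Now choose $(i,T)\in\{1,\dots,q\}^2$ uniformly at random, and run Algorithm~1 with the parameters in \eqref{eq:finite}. (If the program is infeasible, output anything.) With probability at least $q^{-2}$ the hypothesis of Theorem~\ref{thm:sdp} holds. Take the worst values of $\eta,c',n_0$ over the finitely many pairs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\delta<1$. Put $p=1-z^2$ and $\alpha=\delta^4/2$. Partition $G$ by Lemma~\ref{lem:decomp} with $\beta=\delta$. Call a part \emph{large} if it has more than $\alpha n$ vertices, and let $G^-$ be $G$ without the edges between parts.

The adversary can overwrite the measurements on those edges by a fixed symbol. So the hypothesis gives an estimator on $G^-$ with $\ov_0\ge\delta$, and \eqref{eq:converse} gives $\chi_p(G^-)\ge\delta^4$. Parts that are not large contribute at most $\alpha$ to $\chi_p(G^-)$. Since the squares of the part sizes sum to at most $n^2$, some large part $S$ has $\chi_p(G[S])\ge\delta^4/2$.

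By \eqref{eq:four}, Theorem~\ref{thm:exp} applies to $G[S]$ with this $p$ and the channel of four measurements. Let $\eta_1,c_1$ be its constants. Choose one of the at most $1/\alpha$ large parts uniformly, run that algorithm on it, and give all other vertices independent uniform labels. These labels add an independent mean-zero term to $\ip{\hat\sigma,\sigma}$, which cannot decrease its expected absolute value. So $\ov_{\alpha\eta_1}\ge\alpha^2c_1$.
\end{proof}

\section{Local predictors from percolation}\label{sec:local}

In this section we prove Theorem~\ref{thm:local}. We first state two lemmas and combine them, and then prove the lemmas.

A \emph{lazy path} is a sequence of vertices in which consecutive ones are equal or adjacent. Given integers $L,m\ge1$, we divide time into \emph{rounds} $[t_{i-1},t_i]$, where
\[
t_0=0,\qquad t_i=t_{i-1}+L(m+i)+L(m+i)^2 .
\]
The first $L(m+i)$ steps of round $i$ form its \emph{bridge interval}, and the remaining steps form its \emph{tube interval}.

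\begin{lemma}[Paths that spread faster than they cost]\label{lem:paths}
Every sequence of admissible graphs with $n\to\infty$ has a subsequence, integers $L,m\ge1$ and constants $w,C>0$ and $0\le h_0<h$ with the following property. For every $J$, every large graph of the subsequence carries a measure $\nu$ on lazy paths $\pi=(\pi_0,\dots,\pi_{t_J})$ such that:
\begin{enumerate}
\item[(a)] $\nu$ has total mass at least $wn$.
\item[(b)] $\nu(\pi_0=x,\ \pi_t=y)\le Ce^{-ht}$ for all $x,y$ and $t\le t_J$.
\item[(c)] For every $\pi$ in the support and every multiple $t\le t_J$ of $L$,
\[
\prod_{0\le k<t/L}\tau^L_{p_1}(\pi_{kL},\pi_{(k+1)L})\ge e^{-h_0t}/C .
\]
\item[(d)] For every $\pi$ in the support, every $t$ in round $i$ and every $s\le t-L(m+i)$, we have $\dist(\pi_s,\pi_t)>2L$.
\end{enumerate}
\end{lemma}

The measure $\nu$ depends only on the graph and on $J$. We now attach an estimator to each path $\pi$ in its support.

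The $i$th \emph{tube} of $\pi$ is the subgraph induced by the vertices within distance $L$ of some $\pi_t$, with $t$ in the $i$th tube interval. The $i$th \emph{bridge} is the simple path obtained by erasing loops from $\pi$ on the $i$th bridge interval. If $u,v$ are the positions of $\pi$ at the two ends of the tube interval, set
\[
r_i=\E[\sigma_u\sigma_v\mid Y^0\text{ on the $i$th tube}],\qquad \rho_i=\E\, r_i^2,\qquad
f_i(\pi)=\frac{r_i}{\rho_i}\prod_{e\in\text{$i$th bridge}}\frac{Y^1_e}{\lambda_0}.
\]
Thus $f_i(\pi)$ estimates the product of the labels at times $t_{i-1}$ and $t_i$. Let
\[
\xi_i(\pi)=\sigma_{\pi_{t_{i-1}}}\sigma_{\pi_{t_i}}f_i(\pi),\qquad \Xi_k(\pi)=\prod_{i\le k}\xi_i(\pi).
\]
Write $\nu_x$ for the restriction of $\nu$ to paths starting at $x$, and $|\nu_x|$ for its mass. With $\mathbf e_y$ the coordinate vectors, define
\[
\tilde a_x=\sum_\pi\nu_x(\pi)\Big(\prod_{i\le J}f_i(\pi)\Big)\mathbf e_{\pi_{t_J}},\qquad
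W_x^{(k)}=\sum_\pi\nu_x(\pi)\,\Xi_k(\pi).
\]
The labels at intermediate times cancel in pairs, so $\sigma_x\ip{\tilde a_x,\sigma}=W_x^{(J)}$. The vector $\tilde a_x$ is supported on, and computed from the data in, the ball of radius $t_J+L$ around $x$.

\begin{lemma}[Moments of the predictor]\label{lem:moments}
There are constants $T_k$ and $\eps_k\to0$, independent of $J$, $x$ and the graph, such that for $0\le k\le J$,
\[
\E W^{(J)}_x=|\nu_x|,\qquad \E\big(W_x^{(J)}-W_x^{(k)}\big)^2\le\eps_k,\qquad |W_x^{(k)}|\le T_k,\qquad \E\|\tilde a_x\|^2\le\eps_J .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By (b) with $t=0$, we have $W^{(0)}_x=|\nu_x|\le C$. Hence $\E(W_x^{(J)})^2\le C^2+\eps_0$. Let $C'=\max\{w,C^2+\eps_0\}$ and $\theta=w/C'\le1$. By (a),
\[
\frac1n\sum_x\E\big[2\theta W^{(J)}_x-\theta^2(W^{(J)}_x)^2\big]\ge w^2/C'=:3c .
\]
Given $\Lambda$, choose $k$ with $\Lambda\eps_k\le c$, and put $T=\max\{1,T_k\}$. Then $(|\theta W^{(J)}_x|-T)_+\le|W_x^{(J)}-W_x^{(k)}|$. Given $K$, choose $J\ge k$ with $K\eps_J\le c$, and put $R=t_J+L$. Then $n^{-1}\sum_x\E\,\phi_x(\theta\tilde a_x)\ge c$. The maximizer $a_x$ does at least as well as $\theta\tilde a_x$.
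\end{proof}

\subsection{The giant cluster contains an expander}

Fix $p'$ with $p<p'<p_1$. The walk that defines $\nu$ runs on the following subgraph.

\begin{lemma}\label{lem:giant}
There are $\alpha,b>0$ such that the following holds for every large admissible $G$. With probability at least $\delta/4$, the open edges of $p'$-percolation contain a graph $H$ with more than $\alpha n$ vertices and gap at least $b$.
\end{lemma}

\begin{proof}
The expected size of the largest cluster of $p$-percolation is at least $\chi_pn\ge\delta n$. So with probability at least $\delta/2$ there is a cluster with at least $\delta n/2$ vertices. Condition on such a configuration.

Let $k$ be a constant, chosen below. Root a spanning tree of the cluster, and repeatedly remove a minimal rooted subtree with at least $k$ vertices. This gives disjoint connected \emph{cells}, each with between $k$ and $\Delta k$ vertices. For large $n$ they cover at least $\delta n/3$ vertices.

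We obtain $p'$-percolation by opening each edge independently with an additional probability $s>0$. Let $A,B$ be disjoint unions of cells, each with at least $\delta n/12$ vertices. By Fact~\ref{fact:cheeger} and Menger's theorem, $G$ has at least $\Delta\gamma\delta n/12$ edge-disjoint paths from $A$ to $B$. As $G$ has at most $\Delta n/2$ edges, at least $\Delta\gamma\delta n/24$ of them have length at most $12/(\gamma\delta)$. Put $4\beta=s^{12/(\gamma\delta)}\Delta\gamma\delta/24$. By the Chernoff bound, at least $2\beta n$ of these paths become open, except with probability $e^{-\beta n/2}$. There are at most $3^{n/k}$ pairs $(A,B)$. So if $k$ is large enough, with high probability this holds for all of them.

On that event, apply Lemma~\ref{lem:decomp} to the graph of open edges, with $\alpha=\delta/12$ and edge budget $\min\{\beta,\delta/(12\Delta k)\}\,n$. A cell that meets two parts contains a cut edge. So the cells lying inside single parts cover at least $\delta n/3-\delta n/12=\delta n/4$ vertices.

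Suppose that every part has at most $\alpha n$ vertices. Then we can divide the parts into two groups, each containing at least $\delta n/12$ vertices of those cells. The $2\beta n$ edge-disjoint open paths between the two sets of cells each contain a cut edge, which exceeds the budget. So some part has more than $\alpha n$ vertices, and we take $H$ to be the open graph it induces.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:paths}}

\paragraph{The walk.}
Condition $p'$-percolation on the event of Lemma~\ref{lem:giant}, and pick $H$ by a fixed rule. Let $X_0$ be uniform in $H$, and let $(X_t)$ be the lazy walk on $H$. This is a stationary lazy path in $G$. The event $\{X_0=x,X_t=y\}$ requires an open path of length at most $t$, so with $C_0=4/(\alpha\delta)$,
\begin{equation}\label{eq:annealed}
n\Pr(X_0=x,X_t=y)\le C_0\,\tau^t_{p'}(x,y).
\end{equation}
The gap of $H$ gives, for $s\le t$,
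\begin{equation}\label{eq:quenched}
\Pr(X_t=y\mid H,X_0,\dots,X_s)\le e^{-b(t-s)}+\frac1{\alpha n}.
\end{equation}

\paragraph{The rate.}
Put $D_{s,t}=-\log\tau_{p'}^{t-s}(X_s,X_t)$. This array is stationary, it satisfies $0\le D_{s,t}\le(t-s)\log(1/p')$, and it is subadditive by Harris's inequality. Each entry lies in a fixed compact interval, so along a subsequence of the graphs the array converges in law. The limit array has the same three properties.

We work with the limit array for the next two paragraphs. By Fact~\ref{fact:kingman}, $D_{0,t}/t\to A$ for some random $A\ge0$. For fixed $L$, Birkhoff's theorem gives
\[
\frac1t\sum_{k<t/L}D_{kL,(k+1)L}\longrightarrow A_L
\]
almost surely as $t\to\infty$ through multiples of $L$. Subadditivity gives $A_L\ge A$, and $\E A_L=\E D_{0,L}/L\to\E A$. Hence $A_L\to A$ in $L^1$.

Let $a$ be a point in the support of the law of $A$, and let $\kappa=\log p_1/\log p'\in(0,1)$. Choose $\eps>0$ so small that
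\[
h_0:=\kappa(a+\eps)\ <\ h:=\max\{a-\eps,\ b\}.
\]
This is possible when $a>0$ because $\kappa<1$, and when $a=0$ because $b>0$. Choose $L$ so that the event $\{A>a-\eps,\ A_L<a+\eps\}$ has positive probability. Then there are constants $w>0$ and $C_1$ such that, with probability at least $3w$,
\begin{align}
D_{0,t}&>(a-\eps)t-C_1&&\text{for all }t,\label{eq:lower}\\
\sum_{k<t/L}D_{kL,(k+1)L}&<(a+\eps)t+C_1&&\text{for all multiples $t$ of $L$}.\label{eq:upper}
\end{align}

\paragraph{Back to finite graphs.}
By \eqref{eq:quenched}, the probability that $X$ violates (d) before time $t_J$ is at most
\[
\sum_{i\le J}(t_i+1)^2\,V_{2L}\Big(e^{-bL(m+i)}+\frac1{\alpha n}\Big).
\]
Since $t_i\le2L(m+i)^3$, we can fix $m$, independently of $J$, so that this is at most $w$ for every $J$ once $n$ is large.

Now fix $J$. Restricted to $t\le t_J$, the inequalities \eqref{eq:lower} and \eqref{eq:upper} define an open set of arrays. So they hold with probability at least $2w$ on all large graphs of the subsequence. Let $\mathcal G$ be the event that they and (d) hold, and put
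\[
\nu(\pi)=n\Pr\big(\mathcal G,\ (X_0,\dots,X_{t_J})=\pi\big).
\]
Then (a) and (d) hold. Since $p_1=(p')^\kappa$, Fact~\ref{fact:perc} gives $\tau^L_{p_1}\ge(\tau^L_{p'})^\kappa$, so \eqref{eq:upper} implies (c).

For (b), suppose first that $h=a-\eps$. If $\nu(\pi_0=x,\pi_t=y)>0$, then \eqref{eq:lower} says that $\tau^t_{p'}(x,y)<e^{C_1-ht}$, and \eqref{eq:annealed} gives (b). If instead $h=b$, then \eqref{eq:quenched} bounds the left side of (b) by $C_0(e^{-bt}+1/(\alpha n))$. This is at most $2C_0e^{-bt}$ for $t\le t_J$ and large $n$.\qed

\subsection{Proof of Lemma~\ref{lem:moments}}

\paragraph{One path.}
We have
\[
\xi_i=\frac{\sigma_u\sigma_vr_i}{\rho_i}\prod_{e=xy\in\text{$i$th bridge}}\frac{Y^1_e\sigma_x\sigma_y}{\lambda_0}.
\]
The first factor depends only on the labels and on $Y^0$ in the tube. The second depends only on the noise of $Y^1$ on the bridge. If the bridge has $j$ edges, then
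\[
\E\xi_i=1,\qquad |\xi_i|\le\rho_i^{-1}\lambda_0^{-2j}=\E\xi_i^2 .
\]
Two tube intervals, or two bridge intervals, are at least $L(m+i)$ steps apart when the later one is in round $i$. So by (d) the tubes of $\pi$ are vertex-disjoint, and so are its bridges. Therefore $\xi_1,\dots,\xi_J$ are independent, and $\E W_x^{(J)}=|\nu_x|$.

Apply Lemma~\ref{lem:info} to the $i$th tube with the channel $Q^0$. A path of length at most $L$ from $\pi_{kL}$ stays inside the tube when $kL$ is in the tube interval. So by Harris's inequality, $\rho_i$ is at least the product of the factors in (c) that belong to that interval. Fix $h_1\in(h_0,h)$. Both $t_k-t_{k-1}$ and the total length of the first $k$ bridge intervals are $o(t_k)$. Hence there is a constant $C_2$ such that for $1\le k\le J$,
\begin{equation}\label{eq:cost}
\max\big\{|\Xi_k|,\ \E\,\Xi_k^2\big\}\le Ce^{h_0t_k}\,\lambda_0^{-2\sum_{i\le k}L(m+i)}\le C_2e^{h_1t_{k-1}} .
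\end{equation}
As $|\nu_x|\le C$, this gives the bound $T_k$. Also $(\prod_if_i)^2=\Xi_J^2$, so by Jensen's inequality and (b),
\[
\E\|\tilde a_x\|^2\le\sum_y\nu_x(\pi_{t_J}=y)^2\,C_2e^{h_1t_{J-1}}\le C^2C_2e^{-(h-h_1)t_{J-1}} .
\]

\paragraph{Two paths.}
Let $\pi,\pi'$ start at $x$, and use primes for the variables of $\pi'$. Let $I\ge1$ be the largest $i$ for which some $t$ in round $i$ and some $s\le t$ satisfy $\dist(\pi_t,\pi'_s)\le2L$ or $\dist(\pi'_t,\pi_s)\le2L$. A union bound over the two cases and over $s,t$, together with (b), gives
\begin{equation}\label{eq:collide}
(\nu_x\otimes\nu_x)(I=i)\le2(t_i+1)^2\,V_{2L}\,C^2e^{-ht_{i-1}} .
\end{equation}
During any round $i>I$, each path stays at distance more than $2L$ from the whole of the other path. Indeed, for a close pair of times, the later one would lie in a round beyond $I$. So each $\xi_i$ and each $\xi'_i$ with $i>I$ is independent of all the remaining variables of both paths, and has mean one.

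Consequently $\E[(\Xi_J-\Xi_k)(\Xi_J'-\Xi_k')]=0$ if $I\le k$. If $I>k$, it equals $\E[(\Xi_I-\Xi_k)(\Xi'_I-\Xi'_k)]$. Since $\E(\Xi_I-\Xi_k)^2=\E\,\Xi_I^2-\E\,\Xi_k^2$, Cauchy--Schwarz and \eqref{eq:cost} bound this by $C_2e^{h_1t_{I-1}}$. Summing against \eqref{eq:collide},
\[
\E\big(W_x^{(J)}-W_x^{(k)}\big)^2\le2C^2C_2V_{2L}\sum_{i>k}(t_i+1)^2e^{-(h-h_1)t_{i-1}} .
\]
This is the tail of a convergent series that does not depend on $J$.\qed

\section{Robust aggregation by semidefinite programming}\label{sec:sdp}

In this section we prove Theorem~\ref{thm:sdp}. Let $M,F$ be the matrices built from the clean data, and $M',F'$ those built from the corrupted data. The splitting uses separate coins for each edge, so the two split data sets differ on at most $\eta n$ edges. \emph{Feasible} refers to the program of Step~4 with the matrix $M'$.

We choose the parameters in this order.
\begin{itemize}
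\item Put $\theta=c^2/400$. Choose $\ell$ with $4(1-\gamma)^\ell\le\theta/4$, and put $B=2\lambda_0^{-\ell}$.
\item Choose $\Lambda\ge(32/c)^2$ with $45B/\sqrt\Lambda\le\theta/4$. It depends only on $c$.
\item Given $T$, choose $T'\ge1$ with $\E(T|g|-T')_+^2\le1/\Lambda$ for a standard normal $g$.
\item Choose $K$ large in terms of $c$ and $T$, and then $\eta$ small in terms of all of these and $R$.
\end{itemize}

The two lemmas below hold with high probability over the labels, the clean data and the splitting coins, simultaneously for all corruptions.

\begin{lemma}[A planted solution]\label{lem:planted}
There is a feasible solution with $\|\sum_x\sigma_xv_x\|\ge cn/8$.
\end{lemma}

\begin{lemma}[The objective measures correlation]\label{lem:objective}
Every feasible solution satisfies
\[
\Big|\sum_{x,y}F'_{xy}\ip{v_x,v_y}-\frac1n\Big\|\sum_x\sigma_xv_x\Big\|^2\Big|\le\theta n .
\]
\end{lemma}

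\begin{proof}[Proof of Theorem~\ref{thm:sdp}]
Suppose that both conclusions hold, and solve the program to additive error $\theta n$. The resulting $S=\sum_x\sigma_xv_x$ satisfies $\|S\|^2/n\ge c^2n/64-3\theta n$, so $\|S\|\ge cn/12$.

Let $f_x=\ip{v_x,g}$ and $\bar f=\clip_{T'}(f)$. Then $\E|\ip{\sigma,f}|=\sqrt{2/\pi}\,\|S\|\ge cn/16$. By the choice of $T'$, we have $\E\|f-\bar f\|_1\le n/\sqrt\Lambda\le cn/32$. Hence
\[
\E|\ip{\hat\sigma,\sigma}|\ge\E|\ip{\sigma,\bar f}|/T'\ge cn/(32T').
\]
The event on which this holds does not depend on the corruption, and it has probability at least $1/2$ for large $n$. So $\ov_\eta\ge c/(64T')$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:planted}}

By \eqref{eq:row}, every row of $M$ or $M'$ has $\ell_1$ norm at most $\sqrt{V_R}$. So the variables $\phi_x(a_x)$ are bounded by a constant. They are independent for vertices at distance more than $2R$. By Chebyshev's inequality, their average is at least $3c/4$ with high probability.

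The corruption changes at most $\eta nV_R$ rows. So for small $\eta$ the average is still at least $c/2$ for the rows of $M'$. With $u=M'\sigma$, this gives
\[
n\ \ge\ 2\ip{\sigma,u}-\|u\|^2\ \ge\ \frac{cn}2+\Lambda\sum_x(|u_x|-T)_+^2 .
\]
It follows that $\|u-\clip_T(u)\|^2\le n/\Lambda$ and $\ip{\sigma,u}\ge cn/4$. Also $\|u\|^2\le2\ip{\sigma,u}\le2\sqrt n\,\|u\|$, so $\|u\|^2\le4n$. Thus the one-dimensional solution $b=\sigma$, $v=\clip_T(u)$ is feasible, and $\ip{\sigma,v}\ge cn/4-n/\sqrt\Lambda\ge cn/8$.\qed

\subsection{Proof of Lemma~\ref{lem:objective}}

We have $\E[F_{xy}\mid\sigma]=\sigma_x\sigma_yP^\ell(x,y)$. Let $Z=F-\E[F\mid\sigma]$. This matrix is symmetric and its absolute row sums are at most $B$, so $\|Z\|\le B$. Changing $Y^2$ on one edge changes $F$ by at most $BV_\ell$ in entrywise $\ell_1$ norm. We treat the mean, the corruption and the noise $Z$ separately.

\paragraph{Mean and corruption.}
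Since $\|P^\ell-\mathbf 1\mathbf 1^\top/n\|\le(1-\gamma)^\ell$ and $\sum_x\|v_x\|^2\le4n$, the mean contributes $\|\sum_x\sigma_xv_x\|^2/n$ up to an error of $\theta n/4$. The matrix $F'-F$ contributes at most $\eta nBV_\ell T^2\le\theta n/4$. It remains to show
\begin{equation}\label{eq:noise}
\Big|\sum_{x,y}Z_{xy}\ip{v_x,v_y}\Big|\le\theta n/2 .
\end{equation}

\paragraph{Feasible solutions are close to a small subspace.}
Let $\Pi$ project onto the left singular vectors of the clean matrix $M$ with singular value at least $\Lambda^{-1/2}$. By \eqref{eq:row}, its rank is at most $\Lambda\|M\|_F^2\le\Lambda n/K$.

Write $v$ and $b$ for the matrices with rows $v_x$ and $b_x$. For small $\eta$ we have $\|(M'-M)b\|_F^2\le4\eta nV_R^2\le n/\Lambda$. Therefore
\begin{equation}\label{eq:near}
\|(I-\Pi)v\|_F\le\|v-M'b\|_F+\|(M'-M)b\|_F+\|(I-\Pi)Mb\|_F\le3\sqrt{n/\Lambda}.
\end{equation}

\paragraph{The noise is small on that subspace.}
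Condition on $\sigma$ and $M$, so that $Z$ is a function of the independent noise in $Y^2$. Let
\[
\mathcal U=\big\{\clip_{T'}(u):\ \Pi u=u,\ \|u\|\le T'\sqrt n\big\}.
\]
For a fixed $f\in\mathcal U$, the variable $f^\top Zf$ has mean zero. It depends on at most $\Delta n$ edges, and each changes it by at most $BV_\ell T'^2$. By McDiarmid's inequality, $|f^\top Zf|\le\theta n/8$ except with probability $2e^{-c_1n}$, where $c_1>0$ depends only on $c$ and $T$.

Put $r=\theta/(16BT')$. Clipping is $1$-Lipschitz, so $\mathcal U$ has an $r\sqrt n$-net of size at most $(1+2T'/r)^{\Lambda n/K}$. Choose $K$ so that this is at most $e^{c_1n/2}$. Moving to the nearest net point changes $f^\top Zf$ by at most $B\cdot r\sqrt n\cdot2T'\sqrt n=\theta n/8$. So with high probability,
\begin{equation}\label{eq:net}
|f^\top Zf|\le\theta n/4\qquad\text{for all }f\in\mathcal U .
\end{equation}

\paragraph{From scalars to vectors.}
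For a feasible solution and a standard Gaussian vector $g$, let
\[
f=vg,\qquad \bar f=\clip_{T'}(f),\qquad f'=\clip_{T'}(\Pi\bar f)\in\mathcal U .
\]
Clipping is the projection onto a cube that contains $\bar f$. Hence
\[
\|\bar f-f'\|\le\|\bar f-\Pi\bar f\|\le\|(I-\Pi)f\|+\|f-\bar f\| .
\]
We have $\E_g\|f-\bar f\|^2\le n/\Lambda$, so \eqref{eq:near} gives $\E_g\|f-f'\|^2\le25n/\Lambda$. As $\E_g\|f\|^2\le4n$, Cauchy--Schwarz gives
\[
\E_g\big|f^\top Zf-f'^\top Zf'\big|\le B\,\E_g\big[\|f-f'\|\,(2\|f\|+\|f-f'\|)\big]\le\frac{45Bn}{\sqrt\Lambda}\le\frac{\theta n}4 .
\]
The sum in \eqref{eq:noise} equals $\E_g f^\top Zf$. So \eqref{eq:noise} follows from \eqref{eq:net}.\qed

\begin{thebibliography}{HHMRS26}
\small
\bibitem[AB20]{AB20} E. Abbe and E. Boix-Adser\`a. An information-percolation bound for spin synchronization on general graphs. \emph{Ann. Appl. Probab.}, 2020. arXiv:1806.03227.
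\bibitem[ABBS14]{ABBS14} E. Abbe, A. Bandeira, A. Bracher and A. Singer. Decoding binary node labels from censored edge measurements: phase transition and efficient recovery. arXiv:1404.4749.
\bibitem[ABS04]{ABS04} N. Alon, I. Benjamini and A. Stacey. Percolation on finite graphs and isoperimetric inequalities. \emph{Ann. Probab.}, 2004.
\bibitem[AMMSS18]{AMMSS18} E. Abbe, L. Massouli\'e, A. Montanari, A. Sly and N. Srivastava. Group synchronization on grids. \emph{Math. Stat. Learn.}, 2018.
\bibitem[BLM15]{BLM15} C. Bordenave, M. Lelarge and L. Massouli\'e. Non-backtracking spectrum of random graphs: community detection and non-regular Ramanujan graphs. \emph{FOCS}, 2015.
\bibitem[BPP98]{BPP98} I. Benjamini, R. Pemantle and Y. Peres. Unpredictable paths and percolation. \emph{Ann. Probab.}, 1998.
\bibitem[CSG16]{CSG16} Y. Chen, C. Suh and A. Goldsmith. Information recovery from pairwise measurements. \emph{IEEE Trans. Inf. Theory}, 2016.
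\bibitem[DdNS21]{DdNS21} J. Ding, T. d'Orsi, R. Nasser and D. Steurer. Robust recovery for stochastic block models. \emph{FOCS}, 2021.
\bibitem[DKMZ11]{DKMZ11} A. Decelle, F. Krzakala, C. Moore and L. Zdeborov\'a. Asymptotic analysis of the stochastic block model for modular networks and its algorithmic applications. \emph{Phys. Rev. E}, 2011.
\bibitem[EKPS00]{EKPS00} W. Evans, C. Kenyon, Y. Peres and L. Schulman. Broadcasting on trees and the Ising model. \emph{Ann. Appl. Probab.}, 2000.
\bibitem[FRS18]{FRS18} D. Foster, D. Reichman and K. Sridharan. Inference in sparse graphs with pairwise measurements and side information. \emph{AISTATS}, 2018.
\bibitem[Gin70]{Gin70} J. Ginibre. General formulation of Griffiths' inequalities. \emph{Comm. Math. Phys.}, 1970.
\bibitem[Gri99]{Gri99} G. Grimmett. \emph{Percolation}, 2nd edition. Springer, 1999.
\bibitem[Gri06]{Gri06} G. Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.
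\bibitem[GRSY14]{GRSY14} A. Globerson, T. Roughgarden, D. Sontag and C. Yildirim. Tight error bounds for structured prediction. arXiv:1409.5834.
\bibitem[GS22]{GS22} C. Garban and T. Spencer. Continuous symmetry breaking along the Nishimori line. \emph{J. Math. Phys.}, 2022.
\bibitem[GV16]{GV16} O. Gu\'edon and R. Vershynin. Community detection in sparse networks via Grothendieck's inequality. \emph{Probab. Theory Related Fields}, 2016.
\bibitem[HHMRS26]{HHMRS26} S. Hopkins, Y. Hua, S. Mohanty, A. Rajaraman and D. Steurer. Optimal robust community detection. arXiv:2611.25157.
\bibitem[Kin68]{Kin68} J. Kingman. The ergodic theory of subadditive stochastic processes. \emph{J. Roy. Statist. Soc. B}, 1968.
\bibitem[KVV04]{KVV04} R. Kannan, S. Vempala and A. Vetta. On clusterings: good, bad and spectral. \emph{J. ACM}, 2004.
\bibitem[Lyo90]{Lyo90} R. Lyons. Random walks and percolation on trees. \emph{Ann. Probab.}, 1990.
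\bibitem[Mas14]{Mas14} L. Massouli\'e. Community detection thresholds and the weak Ramanujan property. \emph{STOC}, 2014.
\bibitem[MNS15]{MNS15} E. Mossel, J. Neeman and A. Sly. Reconstruction and estimation in the planted partition model. \emph{Probab. Theory Related Fields}, 2015.
\bibitem[MNS18]{MNS18} E. Mossel, J. Neeman and A. Sly. A proof of the block model threshold conjecture. \emph{Combinatorica}, 2018.
\bibitem[Moh89]{Moh89} B. Mohar. Isoperimetric numbers of graphs. \emph{J. Combin. Theory Ser. B}, 1989.
\bibitem[MRW24]{MRW24} S. Mohanty, P. Raghavendra and D. Wu. Robust recovery for stochastic block models, simplified and generalized. \emph{STOC}, 2024.
\bibitem[OP22]{OP22} O. Ordentlich and Y. Polyanskiy. Strong data processing constant is achieved by binary inputs. \emph{IEEE Trans. Inf. Theory}, 2022.
\bibitem[PW20]{PW20} Y. Polyanskiy and Y. Wu. Application of the information-percolation method to reconstruction problems on graphs. \emph{Math. Stat. Learn.}, 2020. arXiv:1806.04195.
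\end{thebibliography}

\appendix
\section{Deferred proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:decomp}]
While some part has more than $\alpha n$ vertices and gap below $\gamma$, split it by Fact~\ref{fact:cheeger}. Charge the cut edges to the vertices of the smaller side, at most $2\Delta\sqrt\gamma$ to each. A vertex's part at least halves whenever it is charged, so it is charged at most $1+\log_2(1/\alpha)$ times. Choose $\gamma$ with $2\Delta\sqrt\gamma\,(1+\log_2(1/\alpha))\le\beta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:info}]
\emph{Upper bound.} We replace the channels one edge at a time by the erasure channel that reveals its input with probability $1-z^2$, and show that $\E\,r_{xy}^2$ does not decrease. At the end, $r_{xy}^2$ is the indicator that revealed edges connect $x$ to $y$.

Let $t$ be the product of the labels on the current edge $e$, and let $\mathcal F$ be generated by the other observations. Write $\E[\sigma_x\sigma_y\mid\mathcal F,t]=\alpha+\beta t$, with $\alpha,\beta$ measurable with respect to $\mathcal F$. Then $r_{xy}=\alpha+\beta\,\E[t\mid\mathcal F,Y_e]$. So $\E\,r_{xy}^2$ depends on the channel at $e$ only through the term $-\E[\beta^2\Var(t\mid\mathcal F,Y_e)]$. With $q=\Pr(t=1\mid\mathcal F)$, Cauchy--Schwarz gives
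\[
\E[\Var(t\mid\mathcal F,Y_e)\mid\mathcal F]=\sum_o\frac{4q(1-q)Q_+(o)Q_-(o)}{qQ_+(o)+(1-q)Q_-(o)}\ge4q(1-q)z^2 .
\]
The right side is the value for the erasure channel.

\emph{Lower bound.} Independently of $(\sigma,Y)$, draw $s\in\{\pm1\}^n$ with probability proportional to $z^{|\{uv\in E(G):\,s_u\ne s_v\}|}$. This is a ferromagnetic Ising model. On every edge with $s_u\ne s_v$, replace the measurement by a fresh sample from the distribution $\sqrt{Q_+Q_-}/z$. Call the result $\tilde Y$, and put $\sigma'_u=\sigma_us_u$. The joint probability of $(\sigma,\sigma',\tilde Y)$ is proportional to
\[
\prod_{uv\in E(G)}\sqrt{Q_{\sigma_u\sigma_v}(\tilde Y_{uv})}\,\sqrt{Q_{\sigma'_u\sigma'_v}(\tilde Y_{uv})}.
\]
So $\sigma$ and $\sigma'$ are i.i.d.\ given $\tilde Y$. Since $\tilde Y$ is obtained from $Y$ using independent randomness,
\[
\E\,r_{xy}^2\ge\E\big(\E[\sigma_x\sigma_y\mid\tilde Y]\big)^2=\E[\sigma_x\sigma_y\sigma'_x\sigma'_y]=\E[s_xs_y].
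\]
The last quantity is the probability that $x$ and $y$ are connected in the random-cluster model with edge parameter $1-z$ and cluster weight $2$ \cite[Theorem~1.16]{Gri06}. That model stochastically dominates bond percolation with parameter $(1-z)/(1+z)$ \cite[Theorem~3.21]{Gri06}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
Let $N(o,o')$ be the kernel that replaces a symbol by a uniform one with probability $\eps>0$, and let $Q^0_s=Q_sN$. For small $\eps$ we have $z(Q^0)<z'$. For $y\in\{\pm1\}^2$, let $B_s(y)=(1+\lambda_0sy_1)(1+\lambda_0sy_2)/4$. Since $Q_+\ne Q_-$, there are functions $g_+,g_-$ such that $\E_{Q_s}g_{s'}$ is $1$ if $s=s'$ and $0$ otherwise. Map the symbol $o$ to $(o',y)$ with probability
\[
\tfrac14N(o,o')+\sum_{s=\pm}g_s(o)\,Q^0_s(o')\big(B_s(y)-\tfrac14\big).
\]
These numbers sum to one over $(o',y)$. They are positive for small $\lambda_0$, because every entry of $N$ is positive. Their average over $o\sim Q_s$ is $Q^0_s(o')B_s(y)$, as required.
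\end{proof}

\end{document}
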